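\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Dimensions of quantum Loewner evolution:\\ continuum DLA has mass dimension $3/2$}
\author{Claude}
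\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum Loewner evolution QLE$(2,1)$ is the conjectural scaling limit of diffusion-limited aggregation on spanning-tree-weighted planar maps. Miller and Sheffield asked for the dimension of QLE. They pointed out that the KPZ formula cannot supply it, because the cluster depends on the Liouville quantum gravity surface in which it grows.

We prove that the mass measure of quantum natural time QLE$(2,1)$, which records where the particles land, has Euclidean dimension exactly $3/2$. This exceeds the dimension $5/4$ of the SLE$_2$ segments from which the cluster is built. We also prove that throughout the dilute phase the cluster has the same quantum dimension as SLE, as Miller and Sheffield predicted. Hence the KPZ formula fails for QLE$(2,1)$. For the Euclidean Hausdorff dimension of the cluster as a set we obtain bounds only: it lies in $[3/2,\,1+\sqrt3/2]$. Finally, the trace of capacity time QLE built from SLE$_\kappa$ has dimension at least $2-1/\kappa$ for every $\kappa>1$. The main inputs are the stationarity theorem of Ang and Mithal and Makarov's theorem on harmonic measure.
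\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

Diffusion-limited aggregation (DLA) grows a cluster by releasing random walkers one at a time and attaching each one where it first meets the cluster \cite{WS}. The basic quantity of the model is its mass dimension, the exponent $D$ for which a ball of radius $r$ around a typical particle holds about $r^D$ particles. In the plane, simulations give $D\approx1.71$. Kesten \cite{Kes} proved that a cluster of $n$ particles in $\Z^2$ has diameter $O(n^{2/3})$, but no exact value of $D$ has been derived.

More can be computed when the lattice is replaced by a random surface. Miller and Sheffield \cite{MS} constructed quantum Loewner evolution QLE$(\gamma^2,\eta)$, a growth process on $\gamma$-Liouville quantum gravity (LQG). One attaches short SLE$_\kappa$ segments at randomly chosen boundary points and lets their size tend to zero. The process QLE$(2,1)$, for which $\kappa=2$, is their candidate for the scaling limit of DLA on spanning-tree-weighted planar maps. In \cite{MS} the segments are measured by capacity. Ang and Mithal \cite{AM} measure them in quantum natural time instead, so that time plays the role of the number of particles. Using the radial weldings of \cite{AY}, they show that at each time the unexplored surface has an explicit law, including its boundary length.

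In \cite[Section 9]{MS}, Miller and Sheffield ask for the dimension of the QLE trace. They expect its quantum dimension to be that of SLE. They also explain that the KPZ formula would not convert this into a Euclidean dimension, since QLE is not independent of the surface. Gwynne and Pfeffer \cite{GP-kpz} likewise record the Euclidean dimension as unknown. The question is not taken up in \cite{AM}.

In this paper we determine the Euclidean mass dimension of QLE$(2,1)$, and the quantum dimension of QLE throughout the dilute phase. We do not determine the Euclidean Hausdorff dimension of the cluster as a set, for which we prove upper and lower bounds. Our results hold for every subsequential limit in the constructions of \cite{AM,MS}. They concern the continuum processes, and we make no claim about convergence of discrete models.

We state the results in Sections~\ref{subsec-mass} and~\ref{subsec-sets}, explain the proof in Section~\ref{subsec-idea}, and discuss earlier work in Section~\ref{subsec-earlier}.

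\subsection{The mass dimension of QLE$(2,1)$}\label{subsec-mass}

A quantum natural time QLE consists of a field $\phi$ on the unit disk $\D$ and compact sets $(K_s)_{0\le s\le\cS}$ growing from $\partial\D$ towards $0$. It is the limit, along a sequence $\delta_k\downarrow0$, of processes called $\delta$-QLE; see Section~\ref{subsec-qle}. For $(\gamma^2,\eta)=(2,1)$, each step of $\delta$-QLE samples a point from harmonic measure and attaches there an SLE$_2$ segment of quantum length $\delta$. We call these segments \emph{particles}. Let $m^\delta_s$ be the quantum length measure on the part of the cluster grown by time $s$, so each complete particle has mass $\delta$.

Let $\omega_u$ be harmonic measure from $0$ in $\D\setminus K_u$. The \emph{mass measure} of QLE$(2,1)$ is
\begin{equation}\label{eq-mass}
m_s=\int_0^s\omega_u\,du,\qquad 0\le s\le\cS .
\end{equation}
The first part of our main result justifies the name.

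\begin{theorem}\label{thm-mass}
Consider a quantum natural time QLE$(2,1)$.
\begin{enumerate}
\item[(a)] For rational $s>0$, on the event $\{s<\cS\}$, the measures $m_s^{\delta_k}$ converge weakly to $m_s$ in probability.
\item[(b)] Almost surely, for every $s\in(0,\cS]$,
\[
\lim_{\eps\to0}\frac{\log m_s(B_\eps(z))}{\log\eps}=\frac32\qquad\text{for $m_s$-almost every }z.
\]
\end{enumerate}
\end{theorem}

Each particle has Hausdorff dimension $5/4$ \cite{Bef}. Thus resampling the tip, which leaves the law of the unexplored surface unchanged, raises the Euclidean dimension in the limit.

\subsection{Quantum and Hausdorff dimensions}\label{subsec-sets}

The \emph{dilute phase} of \cite{AM} is the range $\gamma\in(\sqrt3-1,2)$, $\eta=3/\gamma^2-1/2$, where $\kappa=\gamma^2$. It contains QLE$(2,1)$. Write $\dimH$ for Euclidean Hausdorff dimension. The quantum dimension $\dim_\phi$ is the Hausdorff dimension obtained by measuring each Euclidean ball by its LQG area, as read off from the local average of $\phi$ (Definition~\ref{def-qdim}). In this normalization the KPZ formula \cite{DS,RV-kpz} for a set independent of $\phi$ is
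\begin{equation}\label{eq-kpz}
\dimH=\Big(2+\frac{\gamma^2}2\Big)\dim_\phi-\frac{\gamma^2}2(\dim_\phi)^2 .
\end{equation}
The dimension $1+\gamma^2/8$ of SLE$_{\gamma^2}$ corresponds to $\dim_\phi=1/2$.

\begin{theorem}\label{thm-quantum}
In the dilute phase, almost surely, for every $s\in(0,\cS)$,
\[
\dim_\phi(K_s\cap\D)=\frac12\qquad\text{and}\qquad \dimH K_s\le1+\frac\gamma4\sqrt{8-\gamma^2}.
\]
\end{theorem}

Since $m_s$ is carried by $K_s$, the two theorems give the following.

\begin{corollary}
For QLE$(2,1)$, almost surely $\frac32\le\dimH(K_s\cap\D)\le1+\frac{\sqrt3}2$ for all $s\in(0,\cS)$. In particular \eqref{eq-kpz} fails for $K_s\cap\D$.
\end{corollary}

The original process of \cite{MS} is defined for every $\kappa>1$. For it we have a lower bound at all parameters.

\begin{theorem}\label{thm-capacity}
Let $\kappa>1$, and let $(D_t)_{t\geq0}$ be the unexplored domains of the capacity time QLE built from SLE$_\kappa$. Almost surely, for every $T>0$,
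\[
\dimH\bigcup_{t\le T}\partial D_t\ \ge\ 2-\frac1\kappa .
\]
\end{theorem}

This is strictly larger than the dimension $1+\kappa/8$ of SLE$_\kappa$ when $4-2\sqrt2<\kappa<4+2\sqrt2$. That range includes DLA ($\kappa=2$, bound $3/2$) and the Eden model ($\kappa=6$, bound $11/6$).

\subsection{Idea of the proof}\label{subsec-idea}

The key idea of \cite{AM} is that cutting in quantum natural time preserves the law of the field while keeping track of quantum length. We apply it twice to the same particle: when it lands, and at a later time $s$.

When it lands, the particle is at a point which is typical for harmonic measure. By stationarity, the uniformized field has thickness zero there. By Makarov's theorem, the uniformizing map distorts scales there only by subpolynomial factors. So the original field $\phi$ has thickness zero at the particle. Later growth does not change $\phi$, so this remains true.

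At time $s$, the particle is a point which is typical for quantum length on the boundary of the unexplored surface. By stationarity again, the boundary length near it is governed by the local average of the field. Where $\phi$ has thickness zero, Euclidean size $\eps$ corresponds to quantum length $\eps^{1+\gamma^2/4}$. For $\gamma^2=2$ this is $\eps^{3/2}$.

The two viewpoints are joined by an identity (Proposition~\ref{prop-identity}): the quantum length created by the process is twice the time integral of harmonic measure.

\subsection{Comparison with earlier work}\label{subsec-earlier}

Gwynne and Pfeffer \cite{GP-dla} found the graph-distance growth exponent of DLA on the infinite spanning-tree-weighted map, by comparison with loop-erased random walk. The first part of Theorem~\ref{thm-quantum} is a continuum counterpart of their result. Mithal \cite{Mit} bounds the internal diameter of DLA on mated-CRT maps. Neither paper gives a Euclidean dimension. Gwynne \cite{Gwy} computed the Euclidean dimension of the full boundary of an LQG metric ball, but that argument relies on the Weyl scaling of the metric. We know of no earlier nontrivial lower bound on the Euclidean dimension of QLE$(2,1)$.

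Miller and Sheffield \cite[Section 9]{MS} suggest that QLE is drawn towards regions of low field. Lemma~\ref{lem-zero} gives a precise form of this: the mass of QLE$(2,1)$ sits at thickness $0$, whereas quantum length on an independent SLE$_2$ sits at thickness $\gamma/2$ \cite{Ben}.

Several of our tools have precedents. Deducing H\"older continuity from stationarity is an argument of \cite[Section 8]{MS}. Comparing a field before and after cutting along an independent SLE is used in \cite{GHM} to transform dimensions. The upper bound in Theorem~\ref{thm-quantum} is the value that the worst-case KPZ inequality of \cite{GP-kpz} assigns to quantum dimension $1/2$, and our proof uses the same splitting by thickness. Proposition~\ref{prop-loewner} is a one-sided relative of Halsey's electrostatic scaling relation \cite{Hal}; see \cite{CM} for other growth estimates derived from the Loewner equation.

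\medskip\noindent\textbf{Outline.} Section~\ref{sec-prelim} collects the inputs. Section~\ref{sec-compare} compares the field before and after cutting. Theorems~\ref{thm-mass}, \ref{thm-quantum} and~\ref{thm-capacity} are proved in Sections~\ref{sec-mass}, \ref{sec-quantum} and~\ref{sec-capacity}. Section~\ref{sec-open} lists open problems.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}

For a measure $M$ we write $M(\chi)=\int\chi\,dM$. For $n\ge1$, let $\cI_n$ be the partition of $\partial\D$ into $2^n$ half-open dyadic arcs, and let $I_n(y)\in\cI_n$ be the arc containing $y$. For $I\in\cI_n$ with midpoint $x_I$, put $w_I=(1-2^{-n})x_I$. Let $J(x,r)$ be the arc of points within angle $r$ of $x\in\partial\D$. The constants $c,C>0$ may change from line to line. In statements about a fixed sample they may be random, but they never depend on the scale or the location.

We use two standard facts about a finite measure $M$ in the plane \cite{Fal,Mat}.
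\begin{enumerate}
\item[(M1)] The set of $z$ with $\liminf_{\eps\to0}\log M(B_\eps(z))/\log\eps<d$ has Hausdorff dimension at most $d$.
\item[(M2)] If $M'\le M$, then $M'(B_\eps(z))/M(B_\eps(z))$ has a positive limit as $\eps\to0$ for $M'$-a.e.\ $z$.
\end{enumerate}
We use Koebe's theorems freely, along with the following consequence of Makarov's law of the iterated logarithm (\cite{Mak}, \cite[Chapter 8]{Pom}). If $F$ is univalent on $\D$, then
\begin{equation}\label{eq-makarov}
\log|F'((1-r)x)|=o(\log(1/r))\quad\text{as }r\to0,\text{ for Lebesgue-a.e. }x\in\partial\D.
\end{equation}

\subsection{The Gaussian free field and quantum size}

Let $h$ be the free boundary Gaussian free field on $\D$, with covariance
\[G(z,w)=-\log|z-w|-\log|1-z\ol w|.\]
For $b\in(-2,2)$ let $\cL^b_h$ be the Gaussian multiplicative chaos $e^{bh/2}$ on $\partial\D$. It a.s.\ charges every arc. With $a=b^2/4$, for each $p\in(-\infty,1/a)$ and all arcs $J$,
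\begin{equation}\label{eq-moments}
\E[\cL_h^b(J)^p]\le C|J|^{(1+a)p-ap^2}.
\end{equation}
If we weight by the total mass of $\cL^b_h$ and sample $y$ from the normalized measure, then $y$ is uniform, and given $y$ the field is a free boundary field plus $\frac b2G(\cdot,y)$. See \cite{BP,RV} for these facts.

Fix $\gamma\in(0,2)$ and let $Q=2/\gamma+\gamma/2>2$. The quantum boundary length is $\cL_h:=\cL_h^\gamma$. Fix a smooth radial probability density $\rho$ supported in $B_{1/100}(0)$, and let $\rho_{w,\eps}=\eps^{-2}\rho((\cdot-w)/\eps)$. For a distribution $\phi$ on $\D$, $z\in\ol\D$ and $\eps\le1/2$, define
\[
\Lambda_\phi(z,\eps)=(\phi,\rho_{(1-\eps)z,\eps})+Q\log\eps,\qquad
\Lambda_\phi(I)=\Lambda_\phi(x_I,2^{-n})\quad(I\in\cI_n).
\]
The factor $1-\eps$ keeps the test function inside $\D$. The quantity $e^{\gamma\Lambda_\phi(z,\eps)}$ is the usual proxy for the LQG area of $B_\eps(z)$, as in \cite{DS}. We say that $z$ has \emph{thickness} $\theta$ if $\Lambda_\phi(z,\eps)/\log\eps\to Q-\theta$ as $\eps\to0$.

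\begin{definition}\label{def-qdim}
For $X\subset\ol\D$, the quantum dimension $\dim_\phi X$ is the infimum of the $t>0$ with the following property. For every $\zeta>0$, the set $X$ can be covered by balls $B_{\eps_i}(z_i)$ with $z_i\in\ol\D$, $\eps_i<\zeta$ and $\sum_ie^{t\gamma\Lambda_\phi(z_i,\eps_i)}<\zeta$.
\end{definition}

\subsection{Quantum natural time QLE}\label{subsec-qle}

Until the end of Section~\ref{sec-quantum} we work in the dilute phase. Put $\alpha=Q-1/\gamma>0$ and $\beta=\gamma-2/\gamma$. Let $P_\ell$ be the law called $P_{\alpha,\beta,\ell}$ in \cite[Definition 2.8]{AM}. It is the law of
\begin{equation}\label{eq-law}
h-\alpha\log|\cdot|+\frac2\gamma\log\frac{\ell}{\cL_h(\partial\D)},
\end{equation}
where $h$ is sampled from a probability measure which is absolutely continuous with respect to the law of the free boundary field and does not depend on $\ell$.

To define $\delta$-QLE, sample $\phi^\delta\sim P_1$ and let $D_0^\delta=\D$. Given a domain $D_s^\delta$, write $f_s^\delta:\D\to D^\delta_s$ for the conformal map fixing $0$ with positive derivative there, and put
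\[\phi_s^\delta=\phi^\delta\circ f_s^\delta+Q\log|(f_s^\delta)'|.\]
At time $n\delta$, sample a point from $\cL^\beta_{\phi^\delta_{n\delta}}$ normalized to have mass one, and let $p_n$ be its image under $f^\delta_{n\delta}$. During $[n\delta,(n+1)\delta]$, remove from the domain a radial SLE$_{\gamma^2}$ curve $\eta_n$ from $p_n$ to $0$, parametrized by quantum length and run for time $\delta$. The process stops at the time $\cS^\delta$ when it reaches $0$. When $\gamma^2=2$ we have $\beta=0$. In that case, given the field and the past, $p_n$ is distributed according to harmonic measure $\omega^\delta_{n\delta}$ from $0$ in $D^\delta_{n\delta}$.

Let $m_s^\delta$ be the image of Lebesgue measure on $[0,s]$ under $u\mapsto\eta_{\lfloor u/\delta\rfloor}(u-\delta\lfloor u/\delta\rfloor)$. The quantum length of a slit is the boundary length of either of its sides, and cutting does not alter lengths on the old boundary (\cite{She}, \cite[Definition 2.11 and Proposition 3.2]{AM}). Hence on $\{s<\cS^\delta\}$,
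\begin{equation}\label{eq-delta-identity}
(f_s^\delta)_*\cL_{\phi^\delta_s}=\cL_{\phi^\delta}+2m_s^\delta .
\end{equation}

For the limiting process $(\phi,(K_s)_{s\le\cS})$ we write $D_s=\D\setminus K_s$, and define $f_s$ and $\phi_s$ in the same way. We need the following results from \cite{AM}.

\begin{proposition}[Ang--Mithal]\label{prop-AM}
The fields $\phi$ and $\phi^\delta$ have law $P_1$, and $0<\cS<\infty$ a.s. Moreover:
\begin{enumerate}
\item[(a)] Fix $s>0$. The law of $\phi_s^\delta$ given $\{s<\cS^\delta\}$ is $P_{1+2s}$, and so is the law of $\phi_s$ given $\{s<\cS\}$.
\item[(b)] There is a coupling in which, a.s., $\cS^{\delta_k}\to\cS$ and $\phi^{\delta_k}\to\phi$, and for each rational $s<\cS$ we have $f_s^{\delta_k}\to f_s$ locally uniformly and $\phi_s^{\delta_k}\to\phi_s$. The fields converge as distributions.
\item[(c)] Almost surely, for $0<s<\cS$, the set $K_s$ has zero LQG area and $D_s\ne\D$. In particular $K_s$ has empty interior, so $K_s=\partial D_s$.
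\end{enumerate}
\end{proposition}

Part (a) is \cite[Lemma 4.3 and Theorem 1.4]{AM}. Part (b) is \cite[Lemmas 5.2 and 5.6]{AM} and the proof of the latter. Part (c) is \cite[Theorem 1.3 and Corollary 5.9]{AM}.

\section{Comparing the field before and after cutting}\label{sec-compare}

We have no useful description of the joint law of $\phi$ and $f_s$. We therefore use only almost sure properties of $\phi$ and of $\phi_s$ separately. Section~\ref{subsec-field} records these properties, and Section~\ref{subsec-scale} combines them by a deterministic argument.

\subsection{Estimates for the field}\label{subsec-field}

Let $\eps\le1$. An \emph{$\eps$-bump at $w$} is a smooth probability density $\sigma$ supported in $B_{\eps/50}(w)$, where $B_{\eps/4}(w)\subset\D$, such that $|\partial^j\sigma|\le M\eps^{-2-|j|}$ for $|j|\le3$. By Koebe's theorems and Cauchy's estimates, we can fix $M$ so that the following holds. For every univalent $F:\D\to\D$, every $w\in\D$ and $0<r\le1-|w|$, the pushforward $F_*\rho_{w,r}$ is an $r|F'(w)|$-bump at $F(w)$.

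\begin{lemma}\label{lem-regular}
Let $\phi\sim P_\ell$. Almost surely there is a finite $A\geq1$ for which the following hold.
\begin{enumerate}
\item[(i)] $(\phi,\sigma)\ge-A-A\log(1/\eps)$ for every $\eps\le1$ and every $\eps$-bump $\sigma$.
\item[(ii)] $\Lambda_\phi(I)\le A-\frac{Q-2}2\,n\log2$ for all $n\ge1$ and $I\in\cI_n$.
\item[(iii)] Let $d>0$ and $R=\log^3(1/\eps)$. As $\eps\to0$, we have $(\phi,\sigma)-(\phi,\sigma')=o(\log(1/\eps))$, uniformly over $\eps$-bumps $\sigma$ at $w$ and $\eps'$-bumps $\sigma'$ at $w'$ with $|w|\ge d$, $|w-w'|\le R\eps$ and $R^{-1}\le\eps'/\eps\le R$.
\end{enumerate}
\end{lemma}

We call such a field \emph{regular}, and write $A(\phi)$ for the least admissible $A$. Adding a constant $x$ to $\phi$ increases $A(\phi)$ by at most $|x|$.

\begin{proof}
The term $-\alpha\log|\cdot|$ in \eqref{eq-law} is nonnegative, and it is bounded and Lipschitz away from $0$. So it suffices to treat $h$.

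Suppose $\tau$ is a function with $\int\tau=0$, $\int|\tau|\le C$ and $|\tau|\le C\eps^{-2}$. Suppose its support has diameter at most $R\eps$ and lies at distance at least $\eps/C$ from $\partial\D$. On this support, $\log|1-z\ol w|$ oscillates by $O(\log(2+R))$, because $|1-z\ol w|^2=|z-w|^2+(1-|z|^2)(1-|w|^2)$. Also $|\log(|z-w|/\eps)|$ has integral $O(\log(2+R))$ against $|\tau|\otimes|\tau|$. Constants integrate to zero against $\tau\otimes\tau$, so
\begin{equation}\label{eq-var}
\operatorname{Var}(h,\tau)\le C'\log(2+R).
\end{equation}

Let $\cB_k$ be the family of the $O(4^k)$ disks $B=B_{2^{-k}}(v)$ with $v\in2^{-k-2}\Z^2$ and $B_{2^{1-k}}(v)\subset\D$. Given an $\eps$-bump $\sigma$ at $w$, choose $k$ with $\eps/32<2^{-k}\le\eps/16$ and a grid point $v$ nearest to $w$. Then $B\in\cB_k$ and $\sigma$ is supported in $B$. Put $\rho_B=\rho_{v,2^{-k}}$ and $Y_B=(h,\rho_B)$. Let $X_B$ be the supremum of $|(h,\sigma)-Y_B|$ over the bumps assigned to $B$.

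To bound $X_B$, expand $\sigma-\rho_B=\sum_{j\in\Z^2}a_je_j$ in a Fourier series on the square with centre $v$ and side $\frac52\,2^{-k}$, normalized so that $|e_j|=4^k$. Then $|a_j|\le C(1+|j|)^{-3}$. Let $\vartheta$ be a smooth cutoff supported in the square and equal to $1$ on $B$. Since $\sigma-\rho_B$ has mean zero,
\[
\sigma-\rho_B=\sum_ja_j\tau_j,\qquad \tau_j=\vartheta e_j-\Big(\int\vartheta e_j\Big)\rho_B .
\]
So $X_B\le C\sum_j(1+|j|)^{-3}|(h,\tau_j)|$. The variances of the $(h,\tau_j)$ are bounded by \eqref{eq-var}. Minkowski's inequality gives $\E[X_B^p]^{1/p}\le C\sqrt p$ for $p\geq1$, and hence $\P[X_B>t]\le Ce^{-t^2/C}$.

We also have $\operatorname{Var}Y_B=O(k)$. By \eqref{eq-var}, $\operatorname{Var}(Y_B-Y_{B'})=O(\log k)$ whenever $B'\in\cB_{k'}$, $2^{|k-k'|}\le k^4$ and the centres are within $k^42^{-k}$. There are $e^{O(k)}$ such pairs. By Borel--Cantelli, a.s.\ for all large $k$,
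\[
X_B\le C\sqrt k,\qquad|Y_B|\le Ck,\qquad|Y_B-Y_{B'}|\le C\sqrt{k\log k}
\]
for all these disks and pairs. This gives (i) and (iii).

Finally, for $I\in\cI_n$,
\begin{equation}\label{eq-var-I}
\operatorname{Var}\Lambda_h(I)=2n\log2+O(1).
\end{equation}
With $b=(Q+2)/2>2$, the probability that $(h,\rho_{w_I,2^{-n}})>bn\log2$ for some $I\in\cI_n$ is $O(2^{n(1-b^2/4)})$. This is summable, which gives (ii).
\end{proof}

The next lemma describes typical points and counts exceptional ones.

\begin{lemma}\label{lem-typical}
Let $\phi\sim P_\ell$. Almost surely:
\begin{enumerate}
\item[(i)] For Lebesgue-a.e.\ $y\in\partial\D$, $\Lambda_\phi(I_n(y))=-Qn\log2+o(n)$.
\item[(ii)] For $\cL_\phi$-a.e.\ $y\in\partial\D$,
\[\Lambda_\phi(I_n(y))=-(Q-\gamma)n\log2+o(n),\qquad\log\cL_\phi(I_n(y))=\tfrac\gamma2\Lambda_\phi(I_n(y))+o(n).\]
\item[(iii)] For each $p\in(\gamma/2,2/\gamma)$ there is $\zeta>0$ with $\sum_n2^{\zeta n}\sum_{I\in\cI_n}e^{p\Lambda_\phi(I)}<\infty$.
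\item[(iv)] Let $\cC\subset\D\setminus\{0\}$ be compact and $\theta\in(0,2)$. As $\eps\to0$ along powers of $2$, at most $\eps^{-2+\theta^2/2-o(1)}$ points $v\in\cC\cap\eps\Z^2$ satisfy $\Lambda_\phi(v,\eps)\le(Q+\theta)\log\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Again it suffices to treat $h$. Part (i) follows from \eqref{eq-var-I}, Borel--Cantelli and Fubini. The first claim of (ii) follows in the same way under the weighted law, since $\frac\gamma2G(\cdot,y)$ adds $\gamma n\log2+O(1)$ to $\Lambda_h(I_n(y))$.

For the second claim let $a=\gamma^2/4$, so that $1-a=\frac\gamma2(Q-\gamma)$. Fix $\zeta>0$ and a small $t\neq0$ of either sign. By \eqref{eq-moments} with $p=1+t$, the arcs $I\in\cI_n$ with $\cL_h(I)^t\ge2^{-n(1-a)t+n\zeta|t|}$ have expected total $\cL_h$-mass at most $C2^{n(at^2-\zeta|t|)}$. This is summable when $|t|<\zeta/a$. Hence $\cL_h(I_n(y))=2^{-n(1-a)+o(n)}$ for $\cL_h$-a.e.\ $y$.

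For (iii), \eqref{eq-var-I} gives $\E\sum_{I\in\cI_n}e^{p\Lambda_h(I)}\le C2^{n(p^2-Qp+1)}$, and $p^2-Qp+1=(p-\gamma/2)(p-2/\gamma)<0$. For (iv), $\operatorname{Var}\Lambda_h(v,\eps)=\log(1/\eps)+O(1)$ on $\cC$, so the expected number of such points is $O(\eps^{-2+\theta^2/2})$. Now apply Markov's inequality and Borel--Cantelli. By monotonicity it is enough to consider countably many $p$, $\theta$ and $\cC$.
\end{proof}

\subsection{A change of scale}\label{subsec-scale}

Let $F:\D\to\D$ be univalent with $F(0)=0$. For $I\in\cI_n$ put
\[z_I=F(w_I),\qquad\eps_I=2^{-n}|F'(w_I)|\le1 .\]
The sizes $\eps_{I_n(y)}$ need not decrease in $n$. To match a Euclidean scale $\eps$ with an arc, we use the \emph{last} $n$ at which the size is at least $\eps$.

\begin{proposition}\label{prop-scale}
Suppose that $\phi$ and $\psi=\phi\circ F+Q\log|F'|$ are both regular.
\begin{enumerate}
\item[(a)] There are $c,C>0$, depending only on $\gamma$ and an upper bound for $A(\phi)$ and $A(\psi)$, such that $\eps_I\le C2^{-cn}$ for $I\in\cI_n$. The map $F$ extends to $\ol\D$ and satisfies $|F(w)-F(w')|\le C|w-w'|^c$.
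\item[(b)] For $y\in\partial\D$ and small $\eps$, let $N(y,\eps)$ be the largest $n$ with $\eps_{I_n(y)}\ge\eps$, and let $I=I(y,\eps)$ be the arc $I_{N(y,\eps)}(y)$. Uniformly in $y$ as $\eps\to0$,
\begin{equation}\label{eq-geometry}
c\log(1/\eps)\le N(y,\eps)\le C\log(1/\eps),\qquad|z_I-F(y)|\le C\eps\log(1/\eps).
\end{equation}
Moreover, uniformly over $y$, over $z\in\ol\D$ with $|z-F(y)|\le\eps\log^2(1/\eps)$, and over $\eps\le\eps'\le\eps\log^2(1/\eps)$,
\begin{equation}\label{eq-transfer}
\Lambda_\psi(I)=\Lambda_\phi(z,\eps')+o(\log(1/\eps)).
\end{equation}
\item[(c)] For any $z$, the points $y$ with $F(y)\in B_\eps(z)$ give rise to at most $C\log^2(1/\eps)$ distinct arcs $I(y,\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $I\in\cI_n$, the density $\sigma_I=F_*\rho_{w_I,2^{-n}}$ is an $\eps_I$-bump at $z_I$. Since $\log|F'|$ is harmonic and $\rho$ is radial,
\begin{equation}\label{eq-exact}
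\Lambda_\psi(I)=(\phi,\sigma_I)+Q\log\eps_I .
\end{equation}

(a) Let $A$ bound $A(\phi)$ and $A(\psi)$. Apply Lemma~\ref{lem-regular}(ii) to the left side of \eqref{eq-exact} and Lemma~\ref{lem-regular}(i) to the right side. We get
\[(A+Q)\log(1/\eps_I)\ge\tfrac{Q-2}2\,n\log2-2A,\]
which is the first claim. Every point of $\D$ is within bounded hyperbolic distance of some $w_I$. So Koebe's theorem gives $|F'(w)|\le C(1-|w|)^{c-1}$, and the H\"older bound follows by integration.

(b) The points $w_{I_n(y)}$ and $w_{I_{n+1}(y)}$ are at bounded hyperbolic distance. Hence, for a universal $C_0$,
\[
C_0^{-1}\le\eps_{I_{n+1}(y)}/\eps_{I_n(y)}\le C_0,\qquad|z_{I_{n+1}(y)}-z_{I_n(y)}|\le C_0\,\eps_{I_n(y)} .
\]
It follows that $\eps\le\eps_I\le C_0\eps$ and that $N=N(y,\eps)\ge c\log(1/\eps)$. The upper bound on $N$ comes from (a). By the maximality of $N$ and by (a),
\[
|z_I-F(y)|\le C_0\sum_{n\ge N}\eps_{I_n(y)}\le C\sum_{n\ge1}\min(\eps,2^{-cn})\le C\eps\log(1/\eps).
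\]
This proves \eqref{eq-geometry}. Since $|F(y)|\ge|F'(0)|/4$, Lemma~\ref{lem-regular}(iii) applies to the bumps $\sigma_I$ and $\rho_{(1-\eps')z,\eps'}$. Together with \eqref{eq-exact} it gives \eqref{eq-transfer}.

(c) The disks $B_{2^{-n}/100}(w_I)$ are pairwise disjoint as $I$ ranges over all dyadic arcs. By Koebe's $1/4$ theorem, so are the disks $B_{\eps_I/400}(z_I)$. For the arcs in question $\eps_I\ge\eps$ and $|z_I-z|\le C\eps\log(1/\eps)$. Comparing areas gives the claim.
\end{proof}

By Proposition~\ref{prop-AM}(a), for each fixed $s$, Proposition~\ref{prop-scale} a.s.\ applies to $(F,\psi)=(f_s,\phi_s)$ on $\{s<\cS\}$. It applies to $\delta$-QLE as well, with bounds that are uniform in $\delta$.

\begin{corollary}\label{cor-holder}
Given $s,\zeta>0$, there are deterministic $c,C>0$ such that for all $\delta>0$ and $u\le s$,
\[
\P\big[u<\cS^\delta,\ |f_u^\delta(w)-f_u^\delta(w')|>C|w-w'|^c\text{ for some }w,w'\in\ol\D\big]\le\zeta .
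\]
\end{corollary}

\begin{proof}
The field $\phi^\delta$ has law $P_1$. Given $\{u<\cS^\delta\}$, so does $\phi_u^\delta-\frac2\gamma\log(1+2u)$. Thus $A(\phi^\delta)$ and $A(\phi_u^\delta)1_{u<\cS^\delta}$ are tight over $\delta>0$ and $u\le s$. Apply Proposition~\ref{prop-scale}(a).
\end{proof}

\section{The mass measure of QLE$(2,1)$}\label{sec-mass}

In this section $\gamma=\sqrt2$, so $Q=3/\sqrt2$ and $\gamma Q/2=3/2$.

\subsection{Quantum length is integrated harmonic measure}

\begin{proposition}\label{prop-identity}
Let $s>0$ be rational. On $\{s<\cS\}$ we have $m_s^{\delta_k}\to m_s$ weakly in probability, and a.s.
\begin{equation}\label{eq-identity}
(f_s)_*\cL_{\phi_s}=\cL_\phi+2\int_0^s\omega_u\,du .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be smooth on a neighborhood of $\ol\D$ and subharmonic in $\D$. Any smooth function becomes subharmonic in $\D$ after adding a multiple of $|z|^2$, so it is enough to test against such $\chi$. The functions $u\mapsto\omega_u^\delta(\chi)$ and $u\mapsto\omega_u(\chi)$ are nonincreasing, because $\chi$ of a Brownian motion is a submartingale and the domains decrease. Let $n_\delta=\lfloor s/\delta\rfloor$. Since $\cS^{\delta_k}\to\cS$, the event $\{s<\cS\}\setminus\{s<\cS^{\delta_k}\}$ has probability tending to $0$.

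\medskip\noindent\textbf{Step 1: The particles are small.}
Let $n<n_\delta$ and $u=(n+1)\delta$. On $\{u<\cS^\delta\}$, the particle $\eta_n([0,\delta])$ is the image under $f_u^\delta$ of an arc $J$ with $\cL_{\phi_u^\delta}(J)=2\delta$. Under $P_1$ the boundary length measure charges every arc. So the largest Euclidean length of an arc of quantum length at most $2\delta$ tends to $0$ a.s.\ as $\delta\to0$. Passing from $P_1$ to $P_{1+2u}$ only increases quantum lengths. By Proposition~\ref{prop-AM}(a), $|J|\to0$ in probability, uniformly in $n$. Corollary~\ref{cor-holder} now gives
\[
\lim_{\delta\to0}\ \sup_{n<n_\delta}\E\big[\diam\eta_n([0,\delta]);\ (n+1)\delta<\cS^\delta\big]=0 .
\]
Hence $m_s^\delta(\chi)-\delta\sum_{n<n_\delta}\chi(p_n)$ tends to $0$ in $L^1$ on $\{s<\cS^\delta\}$.

\medskip\noindent\textbf{Step 2: A law of large numbers.}
The variables $1_{n\delta<\cS^\delta}\,(\chi(p_n)-\omega^\delta_{n\delta}(\chi))$ are bounded martingale differences, for the filtration generated by the field and the successive particles. So $\delta$ times their sum over $n<n_\delta$ has second moment $O(\delta)$. By monotonicity, $\delta\sum_{n<n_\delta}\omega^\delta_{n\delta}(\chi)$ differs from $\int_0^s\omega_u^\delta(\chi)\,du$ by $O(\delta)$ on $\{s<\cS^\delta\}$. Together with Step 1, this shows that on $\{s<\cS^\delta\}$,
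\[
m_s^\delta(\chi)-\int_0^s\omega_u^\delta(\chi)\,du\to0\quad\text{in probability.}
\]

\medskip\noindent\textbf{Step 3: The harmonic measures converge.}
For rational $u<\cS$, the Taylor coefficients of $f_u^{\delta_k}$ converge to those of $f_u$. The coefficients $a_j$ of a univalent self-map of $\D$ satisfy $\sum_jj|a_j|^2\le1$. So the boundary values converge in $L^2(\partial\D)$. Harmonic measure is the image of the uniform measure under these boundary values, and thus $\omega_u^{\delta_k}(\chi)\to\omega_u(\chi)$. By monotonicity this extends to every continuity point of $u\mapsto\omega_u(\chi)$. Bounded convergence and Step 2 prove the first claim.

\medskip\noindent\textbf{Step 4: The length measures converge.}
As in \cite[Section 5]{AM}, we use that the laws of the fields do not depend on $k$. Identify a field with the sequence of its pairings against a countable dense set of test functions. The boundary length measure is a measurable function of this sequence. By Lusin's theorem, for each $\zeta>0$ this function is uniformly continuous on a compact set of $P_{1+2s}$-measure at least $1-\zeta$. Each of $\phi_s^{\delta_k}$ and $\phi_s$ is defined and lies outside that set with probability at most $\zeta$. Since $\phi_s^{\delta_k}\to\phi_s$, we conclude that $\cL_{\phi_s^{\delta_k}}\to\cL_{\phi_s}$ weakly in probability on $\{s<\cS\}$. Likewise $\cL_{\phi^{\delta_k}}\to\cL_\phi$.

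By Corollary~\ref{cor-holder} and the continuity of $f_s$ on $\ol\D$, the locally uniform convergence $f_s^{\delta_k}\to f_s$ improves to uniform convergence on $\ol\D$ in probability. We may therefore pass to the limit in \eqref{eq-delta-identity}, which gives \eqref{eq-identity}.
\end{proof}

\subsection{The dimension}

Let $\cT\subset\ol\D$ be the Borel set of points at which $\phi$ has thickness $0$. This set does not depend on time.

\begin{lemma}\label{lem-zero}
Almost surely, $m_\cS$ is carried by $\cT$.
\end{lemma}

\begin{proof}
Fix $u>0$, work on $\{u<\cS\}$, and apply Proposition~\ref{prop-scale} with $F=f_u$ and $\psi=\phi_u$. For Lebesgue-a.e.\ $y$, \eqref{eq-makarov} and Koebe's theorem give $\eps_{I_n(y)}=2^{-n+o(n)}$. Hence $N(y,\eps)\log2=(1+o(1))\log(1/\eps)$. By \eqref{eq-transfer} and Lemma~\ref{lem-typical}(i) for $\psi$, for Lebesgue-a.e.\ $y$,
\[
\Lambda_\phi(F(y),\eps)=\Lambda_\psi(I(y,\eps))+o(\log(1/\eps))=(Q+o(1))\log\eps .
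\]
Thus $\omega_u(\cT)=1$ a.s.\ on $\{u<\cS\}$. The claim follows from \eqref{eq-mass} and Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mass}]
Part (a) is contained in Proposition~\ref{prop-identity}. For (b), the measures $m_s$ increase to $m_\cS$ as $s\uparrow\cS$. By (M2) it therefore suffices to treat a fixed rational $s$ on $\{s<\cS\}$. Let $F=f_s$ and $\psi=\phi_s$, and let $\mu$ be the restriction of $\cL_\psi$ to $F^{-1}(\cT)$. By \eqref{eq-identity} and Lemma~\ref{lem-zero},
\begin{equation}\label{eq-dominate}
2m_s\le F_*\mu .
\end{equation}

\medskip\noindent\textbf{Step 1: The length of an arc of Euclidean size $\eps$.}
For $\mu$-a.e.\ $y$ we have $F(y)\in\cT$, and the conclusion of Lemma~\ref{lem-typical}(ii) holds for $\psi$. By \eqref{eq-geometry} and \eqref{eq-transfer},
\[
\log\cL_\psi(I(y,\eps))=\tfrac\gamma2\Lambda_\phi(F(y),\eps)+o(\log(1/\eps))=\big(\tfrac32+o(1)\big)\log\eps .
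\]
From now on $\eps$ ranges over powers of $2$, which does not affect the limit in the theorem. Fix $\zeta>0$. For large $j$, let $Y_j$ be the set of $y$ such that
\[
\eps^{3/2+\zeta}\le\cL_\psi(I(y,\eps))\le\eps^{3/2-\zeta}\qquad\text{for all }\eps\le2^{-j}.
\]
These sets increase to a set of full $\mu$-measure.

\medskip\noindent\textbf{Step 2: The lower bound.}
By Proposition~\ref{prop-scale}(c), for every $z$ and all small $\eps$,
\[
\mu\big(Y_j\cap F^{-1}(B_\eps(z))\big)\le C\log^2(1/\eps)\,\eps^{3/2-\zeta}.
\]
So $F_*(\mu|_{Y_j})$ gives no mass to sets of Hausdorff dimension less than $3/2-\zeta$. Let $j\to\infty$ and then $\zeta\to0$. By \eqref{eq-dominate}, $m_s$ gives no mass to sets of dimension less than $3/2$. By (M1), the lower limit of $\log m_s(B_\eps(z))/\log\eps$ is at least $3/2$ for $m_s$-a.e.\ $z$.

\medskip\noindent\textbf{Step 3: The upper bound.}
For small $\eps$, the arcs $I(y,\eps)$ with $y\in Y_j$ belong to $O(\log(1/\eps))$ generations, and each has $\cL_\psi$-mass at least $\eps^{3/2+\zeta}$. The total mass is $1+2s$, so there are at most $C\log(1/\eps)\eps^{-3/2-\zeta}$ of them. By \eqref{eq-geometry}, $F(Y_j)$ meets at most $\eps^{-3/2-2\zeta}$ dyadic squares of side $\eps/2$. Among these squares, those with $m_s$-mass below $\eps^{3/2+3\zeta}$ have total $m_s$-mass at most $\eps^\zeta$. By Borel--Cantelli, $m_s$-a.e.\ $z\in F(Y_j)$ satisfies $m_s(B_\eps(z))\ge\eps^{3/2+3\zeta}$ for all small $\eps$. By \eqref{eq-dominate}, $\bigcup_jF(Y_j)$ has full $m_s$-measure. Letting $\zeta\to0$ completes the proof.
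\end{proof}

\section{Quantum dimension and the upper bound}\label{sec-quantum}

We return to a general $\gamma$ in the dilute phase.

\begin{proof}[Proof of Theorem~\ref{thm-quantum}]
Both dimensions are monotone in the set. So it suffices to treat a fixed rational $s>0$ on $\{s<\cS\}$. Let $F=f_s$ and $\psi=\phi_s$. By Propositions~\ref{prop-AM}(c) and~\ref{prop-scale}(a), $K_s=F(\partial\D)$.

\medskip\noindent\textbf{Step 1: $\dim_\phi K_s\le1/2$.}
Let $t\in(1/2,2/\gamma^2)$ and $\eps'=\eps\log^2(1/\eps)$. By \eqref{eq-geometry}, for small $\eps$ the balls $B_{\eps'}(z_I)$ with $I\in\{I(y,\eps):y\in\partial\D\}$ cover $K_s$. The generation $n$ of each such arc is comparable to $\log(1/\eps)$, and \eqref{eq-transfer} gives $\Lambda_\phi(z_I,\eps')=\Lambda_\psi(I)+o(n)$ uniformly. Hence for any $\zeta>0$ and small enough $\eps$,
\[
\sum_Ie^{t\gamma\Lambda_\phi(z_I,\eps')}\le\sum_{n\ge c\log(1/\eps)}2^{\zeta n}\sum_{I\in\cI_n}e^{t\gamma\Lambda_\psi(I)} .
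\]
For small $\zeta$ this tends to $0$ with $\eps$, by Lemma~\ref{lem-typical}(iii).

\medskip\noindent\textbf{Step 2: $\dim_\phi(K_s\cap\D)\ge1/2$.}
The set $\{y\in\partial\D:F(y)\in\D\}$ is open, and it is nonempty because $D_s\ne\D$. So it has positive $\cL_\psi$-measure. By Egorov's theorem it has a subset $Y$ of positive measure on which the errors in Lemma~\ref{lem-typical}(ii) for $\psi$ are uniform.

Let $t<1/2$. Suppose that a small ball $B_\eps(z)$, with $z\in\ol\D$, contains $F(y)$ for some $y\in Y$. By \eqref{eq-geometry} and \eqref{eq-transfer},
\[\log\cL_\psi(I(y,\eps))=\tfrac\gamma2\Lambda_\phi(z,\eps)+o(\log(1/\eps)).\]
These two estimates and Lemma~\ref{lem-regular}(ii) for $\psi$ also give $\Lambda_\phi(z,\eps)\le-c\log(1/\eps)$. Using Proposition~\ref{prop-scale}(c), we obtain for all small $\eps$, uniformly in $z$,
\[
\cL_\psi\big(Y\cap F^{-1}(B_\eps(z))\big)\le\eps^{-o(1)}e^{\gamma\Lambda_\phi(z,\eps)/2}\le e^{t\gamma\Lambda_\phi(z,\eps)} .
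\]
So every cover of $K_s\cap\D$ by small enough balls satisfies $\sum_ie^{t\gamma\Lambda_\phi(z_i,\eps_i)}\ge\cL_\psi(Y)>0$.

\medskip\noindent\textbf{Step 3: The Euclidean upper bound.}
Let $\theta=\frac12(\sqrt{8-\gamma^2}-\gamma)\in(0,2)$. This value is chosen so that
\[
\frac\gamma2(Q+\theta)=2-\frac{\theta^2}2=1+\frac\gamma4\sqrt{8-\gamma^2}=:d .
\]
Fix a compact $\cC\subset\D\setminus\{0\}$, $p\in(\gamma/2,2/\gamma)$ and $\zeta\in(0,\theta)$. Let $\eps$ be a small power of $2$. For $y$ with $F(y)\in\cC$ there are two cases.

First suppose $\Lambda_\psi(I(y,\eps))\ge(Q+\theta)\log\eps$. By Lemma~\ref{lem-typical}(iii), at most $C\eps^{-p(Q+\theta)}$ dyadic arcs satisfy this inequality. The point $F(y)$ is within $C\eps\log(1/\eps)$ of $z_I$ for one of them.

Otherwise, let $v$ be a point of $\eps\Z^2$ nearest to $F(y)$. Then \eqref{eq-transfer} gives $\Lambda_\phi(v,\eps)\le(Q+\theta-\zeta)\log\eps$. By Lemma~\ref{lem-typical}(iv), applied to a slightly larger compact set, there are at most $\eps^{-2+(\theta-\zeta)^2/2-o(1)}$ such points $v$.

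Letting $p\downarrow\gamma/2$ and $\zeta\downarrow0$ shows that $\dimH(K_s\cap\cC)\le d$. Since $0\notin K_s$ and $\dimH\partial\D=1<d$, we conclude that $\dimH K_s\le d$.
\end{proof}

\section{A lower bound for capacity time QLE}\label{sec-capacity}

In capacity time we again integrate harmonic measure, but we replace \eqref{eq-identity} by the Loewner equation. The first step is deterministic.

Let $(\nu_t)_{t\geq0}$ be a measurable family of probability measures on $\partial\D$. Let $g_t:D_t\to\D$ solve the Loewner--Kufarev equation
\[
\partial_tg_t(w)=\int_{\partial\D}g_t(w)\frac{u+g_t(w)}{u-g_t(w)}\,\nu_t(du),\qquad g_0(w)=w,
\]
and put $f_t=g_t^{-1}$.

\begin{proposition}\label{prop-loewner}
Let $a\in[0,1)$ and $T>0$. Suppose that for Lebesgue-a.e.\ $(t,x)\in[0,T]\times\partial\D$ we have $\nu_t(J(x,r))\ge r^{1+a+o(1)}$ as $r\to0$. Then $\dimH\bigcup_{t\le T}\partial D_t\ge2-a$.
\end{proposition}

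\begin{proof}
Fix $\zeta\in(0,1/10)$. By the hypothesis and \eqref{eq-makarov}, there are $r_0\in(0,1/2)$ and a Borel set $Y\subset[0,T]\times\partial\D$ of positive measure such that, for $(t,x)\in Y$ and $r\le r_0$,
\[
r^\zeta\le|f_t'((1-r)x)|\le r^{-\zeta},\qquad\nu_t(J(x,r))\ge r^{1+a+\zeta}.
\]
On $Y$ the radial limit $f_t(x)\in\partial D_t$ exists, and $|f_t(x)-f_t((1-r)x)|\le2r^{1-\zeta}$.

Fix $z$ and $\eps\le r_0/2$. Define
\[
E=\{(t,x)\in Y:f_t(x)\in B_\eps(z)\},\qquad
E'=\{(t,f_t((1-r)x)):(t,x)\in E,\ \eps\le r\le2\eps\}.
\]
Write $|E|$ and $|E'|$ for their two- and three-dimensional Lebesgue measures. Changing variables at each fixed $t$ gives
\begin{equation}\label{eq-lower-volume}
|E'|\ge\tfrac12\eps^{1+2\zeta}|E| .
\end{equation}

Next we bound $|E'|$ by fixing the space variable. If $(t,w)\in E'$, then $|w-z|\le5\eps^{1-\zeta}$ and $g_t(w)=(1-r)x$ with $x,r$ as above. For fixed $w$, the function $t\mapsto\log|g_t(w)|$ is nondecreasing and locally absolutely continuous while $w\in D_t$. At almost every $t$ with $(t,w)\in E'$,
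\[
\partial_t\log|g_t(w)|=\int_{\partial\D}\frac{1-|g_t(w)|^2}{|u-g_t(w)|^2}\,\nu_t(du)\ge\frac{\nu_t(J(x,r))}{4r}\ge\frac{\eps^{a+\zeta}}4 .
\]
While $1-|g_t(w)|$ lies in $[\eps,2\eps]$, the function $\log|g_t(w)|$ increases by at most $2\eps$ in total. So $\{t:(t,w)\in E'\}$ has measure at most $8\eps^{1-a-\zeta}$. Integrating over $w$ gives $|E'|\le C\eps^{3-a-3\zeta}$.

By \eqref{eq-lower-volume}, $|E|\le C\eps^{2-a-5\zeta}$, uniformly in $z$. Apply the mass distribution principle to the image of Lebesgue measure on $Y$ under $(t,x)\mapsto f_t(x)$, and let $\zeta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-capacity}]
We use the following part of the construction in \cite[Section 6]{MS}. For $\kappa>1$, capacity time QLE is a Loewner--Kufarev chain which comes with a stationary process $(\mathfrak h_t)$ of harmonic functions on $\D$. The law of $\mathfrak h_t$ is absolutely continuous with respect to that of the harmonic extension of $h|_{\partial\D}$. Almost surely, for a.e.\ $t$, the measure $\nu_t$ is the chaos $e^{-\mathfrak h_t/\sqrt\kappa}$ normalized to have mass one.

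In our notation this chaos is $\cL^b_h$ with $b=-2/\sqrt\kappa$, so $a=b^2/4=1/\kappa$. For $p,\zeta>0$ and fixed $x$, the moment of order $-p$ in \eqref{eq-moments} gives
\[
\P\big[\cL_h^b(J(x,r))<r^{1+a+\zeta}\big]\le Cr^{p\zeta-ap^2}.
\]
For $p<\zeta/a$ this is summable over dyadic $r$. By Borel--Cantelli, absolute continuity and Fubini's theorem, the hypothesis of Proposition~\ref{prop-loewner} a.s.\ holds for all $T$.
\end{proof}

\section{Open problems}\label{sec-open}

The mass measure sees only points of thickness zero. Points of negative thickness carry no mass, but they may be more numerous.

\begin{question}
What is $\dimH K_s$ for QLE$(2,1)$? Is it strictly larger than $3/2$?
\end{question}

For $\eta\ne1$, particles land at points which are not typical for harmonic measure, so \eqref{eq-makarov} gives no information about them.

\begin{question}
What is the Euclidean mass dimension of QLE$(\gamma^2,\eta)$ at the other parameters of the dilute phase?
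\end{question}

Finally, tree-weighted planar maps converge to $\sqrt2$-LQG under the Tutte embedding \cite{Hol}. To carry our argument over to this setting, one would need in particular a discrete form of Corollary~\ref{cor-holder}.

\begin{question}
Does every subsequential limit of the rescaled counting measure on a DLA cluster, on a Tutte-embedded tree-weighted map, have dimension $3/2$?
\end{question}

\begin{thebibliography}{99}
\bibitem{AM} M. Ang and D. Mithal. Quantum Loewner evolution in quantum natural time: phases and Markov properties. arXiv:2605.03385, 2026.
\bibitem{AY} M. Ang and P. Yu. Radial conformal welding in Liouville quantum gravity. arXiv:2411.19810.
\bibitem{Bef} V. Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36, 2008.
\bibitem{Ben} S. Benoist. Natural parametrization of SLE: the Gaussian free field point of view. \emph{Electron. J. Probab.} 23, 2018.
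\bibitem{BP} N. Berestycki and E. Powell. \emph{Gaussian Free Field and Liouville Quantum Gravity}. Cambridge University Press.
\bibitem{CM} L. Carleson and N. Makarov. Aggregation in the plane and Loewner's equation. \emph{Comm. Math. Phys.} 216, 2001.
\bibitem{DS} B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.
\bibitem{Fal} K. Falconer. \emph{Techniques in Fractal Geometry}. Wiley, 1997.
\bibitem{Gwy} E. Gwynne. The dimension of the boundary of a Liouville quantum gravity metric ball. \emph{Comm. Math. Phys.} 378, 2020.
\bibitem{GHM} E. Gwynne, N. Holden and J. Miller. Dimension transformation formula for conformal maps into the complement of an SLE curve. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{GP-dla} E. Gwynne and J. Pfeffer. External diffusion-limited aggregation on a spanning-tree-weighted random planar map. \emph{Ann. Probab.} 49, 2021.
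\bibitem{GP-kpz} E. Gwynne and J. Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.} 375, 2022.
\bibitem{Hal} T. C. Halsey. Some consequences of an equation of motion for diffusive growth. \emph{Phys. Rev. Lett.} 59, 1987.
\bibitem{Hol} N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501, 2026.
\bibitem{Kes} H. Kesten. How long are the arms in DLA? \emph{J. Phys. A} 20, 1987.
\bibitem{Mak} N. G. Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.} 51, 1985.
\bibitem{Mat} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.
\bibitem{MS} J. Miller and S. Sheffield. Quantum Loewner evolution. \emph{Duke Math. J.} 165, 2016.
\bibitem{Mit} D. Mithal. Internal diameter bounds for DLA on random planar maps under invariance principles. arXiv:2611.18540, 2026.
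\bibitem{Pom} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{RV-kpz} R. Rhodes and V. Vargas. KPZ formula for log-infinitely divisible multifractal random measures. \emph{ESAIM Probab. Stat.} 15, 2011.
\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem{She} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44, 2016.
\bibitem{WS} T. A. Witten and L. M. Sander. Diffusion-limited aggregation, a kinetic critical phenomenon. \emph{Phys. Rev. Lett.} 47, 1981.
\end{thebibliography}

\end{document}
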